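\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Emergence of Kolmogorov flows from arbitrary data at high Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D Navier-Stokes equation on a flat torus with small viscosity $\nu$, arbitrary initial vorticity in $L^2$, and an additive noise whose size $\sigma$ may be smaller than any power of $\nu$. First, we consider a generic torus which is not too elongated. We prove that, with probability close to one, the solution turns into the Kolmogorov flow (bar state) of lowest frequency within time $C\nu^{-1}\log\log(1/\sigma)$, and that this flow carries at least a fraction $(\log(1/\sigma))^{-C}$ of the initial energy. For $\sigma=\nu^N$ this establishes selective decay at arbitrarily high Reynolds number, up to logarithmic factors, with no smallness or symmetry of the data. Second, we consider any flat torus, rectangular and square ones included. We show that only spectrally stable eigenfunctions of the Laplacian can be selected. The proof combines the dissipation law for the Dirichlet quotient, the Hamiltonian structure of the linearized Euler equation, and an estimate, uniform in $\nu$, for the probability of remaining near an unstable steady flow.
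\end{abstract}

\section{Introduction}

Let $\mathbb T=\mathbb R^2/\Gamma$ be a flat torus, with points $z=(x,y)$. We consider on $\mathbb T$ the Navier-Stokes (NS) equation for the vorticity,
\begin{equation}\label{NS}
d\omega+U\cdot\nabla\omega\,dt=\nu\Delta\omega\,dt+\sigma\,dW .
\end{equation}
Here $U=U_\omega=(\psi_y,-\psi_x)$, $-\Delta\psi=\omega$, and all functions have zero mean. We write $\|\cdot\|$ for the $L^2$ norm and $\|f\|_{H^1}=\|\nabla f\|$. The noise is
\[
W(t)=\sum_m b_me_m\beta_m(t),\qquad b_m\ne0,\qquad \sum_m b_m^2\|\nabla e_m\|^2<\infty ,
\]
where $\{e_m\}$ is the orthonormal basis of sines and cosines and the $\beta_m$ are independent Brownian motions. For every $\omega(0)\in L^2$ and every path $W\in C([0,\infty);H^1)$, equation \eqref{NS} has a unique solution in $C([0,\infty);L^2)\cap L^2_{loc}([0,\infty);H^1)$. It is a Markov process, and It\^o's formula applies to its energy and enstrophy (\cite[Chapter 2]{KS}).

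Let $0<\lambda_1<\lambda_2<\cdots$ be the distinct eigenvalues of $-\Delta$, and $P_j$ the corresponding projections. The eigenvalues are the numbers $|k|^2$ with $k\ne0$ in the dual lattice $\Gamma^*$, and we fix $k_1\in\Gamma^*$ with $|k_1|^2=\lambda_1$. Every eigenfunction is a steady solution of the Euler equation. A single wave $a\cos(k\cdot z-\theta)$ is called a Kolmogorov flow, or a bar state.

Simulations of 2D flows at high Reynolds number end in coherent structures of the size of the domain, usually bars or dipoles (\cite{YMC} \cite{BS}). The accumulation of energy in the lowest modes was predicted by Kraichnan \cite{Kr}, and for decaying flows it is known as the selective decay hypothesis (\cite{MM}). The rigorous results are of two kinds.

The first kind is local. Following Beck and Wayne \cite{BW}, Lin and Xu \cite{LX} proved the metastability of the lowest bar state for perturbations of size $\nu$, and asked for a larger basin. The optimal linear decay rate was obtained in \cite{IMM} \cite{WZZ}. The basin was enlarged to $\nu^{2/3+}$ in $L^2$ by Wei, Zhang and Zhao \cite{WZZ}, and to $\nu^{1/3}$ in $H^3$ by Chen, Jia, Wei and Zhang \cite{CJWZ}. Linear inviscid damping for the symmetric dipole was proved by Dahne and Jia \cite{DJ}. In these works the solution starts next to the coherent state. They do not explain how a general solution gets there.

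The second kind is global, but for fixed viscosity. When $\sigma=0$, Foias and Saut \cite{FS} proved that the Dirichlet quotient $\|\omega\|^2/\|U\|^2$ tends to an eigenvalue as $t\to\infty$, and that the limit is $\lambda_1$ off a submanifold of positive codimension (see also \cite{MW}). This gives no bound on the time needed. The lowest mode might take over only after the flow has practically come to rest.

In this paper we prove a global result which holds at all large Reynolds numbers. Fix any $\Lambda_0\ge\lambda_1$, and consider all data with
\begin{equation}\label{data}
\|U(0)\|=1,\qquad \|\omega(0)\|^2\le\Lambda_0 .
\end{equation}
By scaling, the first condition is no restriction. Denote
\[
\ell=\log\frac1\sigma,\qquad t_*=\frac{\log(1/\nu)}{20(\Lambda_0+\lambda_2)\,\nu}.
\]
We call the torus \emph{generic} if every eigenvalue $\lambda_j\le\Lambda_0$ has multiplicity two. For $n\ne\pm n'$ in $\mathbb Z^2$, the equation $Q(n)=Q(n')$ defines a hyperplane in the space of quadratic forms $Q$. So the generic tori form an open dense set, and almost every torus is generic for all $\Lambda_0$ at once.

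\begin{theorem}\label{thm1}
Let $\mathbb T$ be generic, with $\lambda_2<4\lambda_1$. There exist $C,\nu_0>0$ such that the following holds for $0<\sigma\le\nu\le\nu_0$ and any data satisfying \eqref{data}. With probability at least $1-\sigma$, for all $0\le t\le t_*$,
\begin{gather}
\ell^{-C}e^{-2\lambda_1\nu t}\le\|U(t)\|^2\le2e^{-2\lambda_1\nu t},\label{main1}\\
\|(I-P_1)\omega(t)\|^2\le\ell^{C}e^{-2(\lambda_2-\lambda_1)\nu t}\|U(t)\|^2 .\label{main2}
\end{gather}
\end{theorem}

The condition $\lambda_2<4\lambda_1$ holds near the square torus, the hexagonal torus, and each rectangular torus of aspect ratio less than two. The theorem has content as long as $\ell$ is below a small power of $1/\nu$. For a polynomially small noise it gives at once:

\begin{corollary}\label{cor1}
In Theorem \ref{thm1} let $\sigma=\nu^N$, with any fixed $N\ge1$. There exist $C_1,C_2$ such that, for small $\nu$, at the time $T=C_1\nu^{-1}\log\log(1/\nu)$ we have
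\[
\|\omega(T)-a\cos(k_1\cdot z-\theta)\|\le\frac{a}{\log(1/\nu)},\qquad a\ge\big(\log(1/\nu)\big)^{-C_2},
\]
for some random $a,\theta$, with probability at least $1-\nu^N$.
\end{corollary}

Thus every flow becomes the lowest bar state while its Reynolds number is still $\nu^{-1}$, up to a power of the logarithm. The noise does not supply this energy, since its total input is $O(\nu^{2N-1}\log(1/\nu))$. It may even be restricted to arbitrarily small scales (Remark \ref{rem-small}). If $P_1\omega(0)=0$, the energy of the bar state is brought there by the nonlinear term. Without noise the statement is false, because data which are periodic for a finer lattice remain so.

To treat all tori, we call an eigenfunction $\phi$ \emph{unstable} if the linearized Euler operator
\[
\cL_\phi\omega=-U_\phi\cdot\nabla\omega-U_\omega\cdot\nabla\phi
\]
has an $L^2$ eigenfunction whose eigenvalue has positive real part. Let $\cS$ be the set of eigenfunctions $\phi$ of $-\Delta$, with eigenvalue at most $\Lambda_0$ and $\|U_\phi\|=1$, which are not unstable.

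\begin{theorem}\label{thm2}
Let $\mathbb T$ be any flat torus.

i) There exists $C>0$, and for each $\delta>0$ there exists $\nu_0>0$, such that the following holds for $0<\sigma\le\nu\le\nu_0$ and any data satisfying \eqref{data}. With probability at least $1-\sigma$, we have $\|U(t)\|^2\ge\frac12e^{-4\Lambda_0\nu t}$ on $[0,t_*]$, and
\begin{equation}\label{main3}
\Big|\Big\{t\in[0,t_*]:\ \dist_{H^1}\Big(\frac{\omega(t)}{\|U(t)\|},\cS\Big)>\delta\Big\}\Big|\le\frac{C\log\ell}{\nu}.
\end{equation}

ii) If $\mathbb T$ is generic, then $\cS$ consists of bar states whose wave vectors are multiples of $k_1$. If also $\lambda_2<4\lambda_1$, then $\cS$ lies in the range of $P_1$.
\end{theorem}

We now describe the ideas of the proof. Up to a negligible noise, the Dirichlet quotient $\Lambda$ obeys the classical law
\[
\frac{d\Lambda}{dt}=-2\nu V ,
\]
where $V$ is the variance of $|k|^2$ in the energy spectrum. Hence $\Lambda$ crosses each spectral gap on the viscous time scale, and it can stall only near an eigenfunction. On a generic torus all these eigenfunctions are bar states. By the Hamiltonian structure used in \cite{LX}, all but the lowest are unstable when $\lambda_2<4\lambda_1$.

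In finite dimensions, a noise of size $\sigma$ drives a solution away from a saddle in time $O(\ell)$ (Kifer \cite{Ki}). There are two difficulties in using this here. First, a stalled solution is close to the saddle only in $L^2_tH^1$, at a distance far larger than $\sigma$ and $\nu$, while the invariant manifolds given by parabolic theory shrink with $\nu$ (\cite{Li}). We compare instead two solutions whose noises differ in one Gaussian coordinate. Their difference is measured in $L^{3/2}$. In this norm the transport and the viscosity cause no growth, and the remaining terms are compact or small. A cone argument, in the spirit of the spectral stability theorem of Keller and Liverani \cite{KL}, then shows that the two solutions separate exponentially.

Second, a solution which has left may come back, and we cannot exclude this. We use only that it must leave again and again. Each departure lowers $\Lambda$ by a small amount. These losses carry $\Lambda$ across the eigenvalue once it is within $\ell^{-4}$ of it, which is the source of the factor $\log\ell$.

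We comment on what is not proved. We do not know whether the logarithmic factors can be removed, or whether random initial data can replace the noise. On rectangular and square tori we do not determine $\cS$. Finally, our time scale is the viscous one. This is unavoidable for general data (Remark \ref{rem-time}), and our results do not replace the faster decay of small non-shear perturbations proved in the works above.

The paper is arranged as follows. Section 2 treats the linear instability of bar states. In Section 3 we estimate the probability of remaining near an unstable steady flow. The theorems are proved in Section 4. The Appendix contains a lemma on the Rayleigh equation.

\section{Linear instability of bar states}

The instability of Kolmogorov flows goes back to Meshalkin and Sinai \cite{MS}; see \cite{DMW} for oblique waves. The following proposition adapts the index argument of \cite[Section 4.2]{LX} to the Floquet boundary conditions which arise on a skew torus. We use Pontryagin's theorem \cite{Po}: if a bounded operator on a complex Hilbert space is symmetric for the form $\langle L\cdot,\cdot\rangle$, where $L$ is bounded, self-adjoint and invertible with negative subspace of dimension $1\le m<\infty$, then it has an invariant subspace of dimension $m$. In particular it has an eigenvalue.

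\begin{proposition}\label{prop-lin}
Let $\pm k$ be the only vectors of length $|k|$ in $\Gamma^*$. If some $q\in\Gamma^*$ is shorter than $k$ and not parallel to $k$, then each bar state with wave vector $k$ is unstable.
\end{proposition}

\begin{proof}
After a rotation, a translation and a scaling, we have $k=(0,1)$ and $U_\phi=(\sin y,0)$, so that
\[
\cL_\phi=-\sin y\,\partial_x(1+\Delta^{-1}).
\]
Write $q=(\kappa,\theta)$, where $\kappa\ne0$ and $\kappa^2+\theta^2<1$. The closed span of the functions $f_n=i^ne^{i(q+nk)\cdot z}$, $n\in\mathbb Z$, is invariant. On it $\cL_\phi=-i\kappa H$, where
\begin{equation}\label{chain}
H=\sin y\,L,\qquad Lf_n=\rho_nf_n,\qquad \rho_n=1-|q+nk|^{-2},
\end{equation}
and $\sin y\,f_n=-\frac12(f_{n+1}+f_{n-1})$. We have $\rho_0<0$ and $\rho_n\to1$ as $|n|\to\infty$. By the assumption on $k$, no $\rho_n$ vanishes. Since $LH=L\sin y\,L$ is self-adjoint, Pontryagin's theorem shows that $H$ has an eigenvalue $c$.

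Let $e^{i\kappa x}\omega(y)$ be an eigenfunction and $e^{i\kappa x}\psi(y)$ its stream function. Then
\[
\sin y\,(\omega-\psi)=c\,\omega,\qquad \omega=\kappa^2\psi-\psi''.
\]
We have $c\ne0$ because $L$ is injective, so $c$ is not real by Lemma \ref{lem-app}. The matrix of $H$ in the basis $f_n$ is real, and therefore $\bar c$ is also an eigenvalue. One of the numbers $-i\kappa c$, $-i\kappa\bar c$ has positive real part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} ii)]
On a generic torus, an eigenfunction with eigenvalue at most $\Lambda_0$ is a bar state. If its wave vector $k$ is not parallel to $k_1$, then $|k|>|k_1|$ and we apply Proposition \ref{prop-lin} with $q=k_1$. Otherwise $k=mk_1$ with $m\in\mathbb Z$. Suppose that $|m|\ge2$ and $\lambda_2<4\lambda_1$. A vector $q$ with $|q|^2=\lambda_2$ is then shorter than $k$ and not parallel to it, and the proposition applies again.
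\end{proof}

\section{Escape from unstable steady flows}

In this section $\mathbb T$ is any flat torus, $\phi$ is a fixed unstable eigenfunction, and $\cL=\cL_\phi$. The constants may depend on $\phi$, but not on $\nu$, $\sigma$ or the data.

\begin{proposition}\label{prop-esc}
There exist $r,\gamma,C,n_0>0$ such that, for all $0<\nu\le r$, $\sigma>0$, $\omega(0)\in L^2$ and integers $n\ge n_0$, the solution of \eqref{NS} satisfies
\[
\mathbb P\Big(\int_j^{j+1}\|\omega(t)-\phi\|_{H^1}\,dt\le r\ \text{ for } j=0,\dots,n-1\Big)\le C\sigma^{-1}e^{-\gamma n}.
\]
\end{proposition}

Let $X$ be the space of mean zero functions in $L^{3/2}$, with norm $|\cdot|$. Write $\cL=-U_\phi\cdot\nabla-B$, where $Bd=U_d\cdot\nabla\phi$. The maps $d\mapsto U_d$ and $B$ are bounded from $X$ to $W^{1,3/2}\subset L^6$. So $B$ is compact on $X$, and by H\"older's inequality
\begin{equation}\label{holder}
|U_d\cdot\nabla w|\le C|d|\,\|w\|_{H^1}.
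\end{equation}

\begin{lemma}\label{lem-dich}
There exist a projection $\Pi\ne0$ on $X$ of finite rank, commuting with $e^{t\cL}$, and $0<\gamma_-<\gamma_+$ such that
\[
|e^{t\cL}(I-\Pi)d|\le Ce^{\gamma_-t}|d|,\qquad |e^{-t\cL}\Pi d|\le Ce^{-\gamma_+t}|\Pi d|,\qquad t\ge0 .
\]
\end{lemma}

\begin{proof}
The group $e^{-tU_\phi\cdot\nabla}$ is isometric on $X$, and bounded on $W^{1,3/2}$ for bounded $t$. By Duhamel's formula, $e^{\cL}-e^{-U_\phi\cdot\nabla}$ maps $X$ boundedly to $W^{1,3/2}$, so it is compact on $X$. Hence the spectrum of $e^{\cL}$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity. There is at least one, as $\phi$ is unstable. Choose a circle centered at $0$, of radius greater than one, which avoids the spectrum and leaves an eigenvalue outside. Let $\Pi$ be the Riesz projection for the spectrum outside this circle. The bounds follow from the spectral radius formula.
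\end{proof}

Trigonometric polynomials are dense in $X$. So we can fix an index $m$ such that
\begin{equation}\label{seed}
f=b_me_m,\qquad \Pi f\ne0 .
\end{equation}
Let $\omega_i=\phi+w_i$, $i=1,2$, be two solutions of \eqref{NS} whose forces differ by $af$, with $a\in\mathbb R$. Their difference $d=w_1-w_2$ satisfies
\begin{equation}\label{diff}
\partial_td=\cL d+\nu\Delta d-U_{w_1}\cdot\nabla d-U_d\cdot\nabla w_2+af .
\end{equation}
We say that the pair is \emph{$r$-close} on an interval with integer end points if $\nu\le r$ and $\int_j^{j+1}\|w_i\|_{H^1}dt\le r$ for $i=1,2$ and every $[j,j+1]$ in that interval. We always take $r\le1$. The next lemma compares \eqref{diff} with the linearized Euler equation.

\begin{lemma}\label{lem-comp}
Let $T\ge1$ be an integer, and let the pair be $r$-close on $[0,T]$. Then
\begin{equation}\label{gron}
|d(t)|\le C_T(|d(s)|+|a|),\qquad 0\le s\le t\le T .
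\end{equation}
Let $d^0$ solve $\partial_td^0=\cL d^0+af$ with $d^0(0)=d(0)$, and put $N=|d(0)|+|a|$. Given $\eta>0$, if $r$ is small in terms of $T$ and $\eta$, then
\begin{equation}\label{weak}
|\Pi(d(T)-d^0(T))|\le\eta N ,
\end{equation}
and, when $a=0$,
\begin{equation}\label{strong}
|d(T)|\le2|d(0)|+\int_0^T|Bd^0(t)|\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Write \eqref{diff} as
\[
\partial_td+U_{\omega_1}\cdot\nabla d-\nu\Delta d=-Bd-U_d\cdot\nabla w_2+af .
\]
The drift is divergence free, so the left side does not increase $L^p$ norms. By \eqref{holder},
\begin{equation}\label{Lp}
|d(t)|\le|d(s)|+\int_s^t\big(|Bd|+C\|w_2\|_{H^1}|d|+|af|\big)\,dt' .
\end{equation}
Gronwall's inequality gives \eqref{gron}. In particular $|d|+|d^0|\le C_TN$ on $[0,T]$.

Let $\chi$ be a Fourier mode, let $t\le T$, and put $\chi_s=e^{(t-s)\cL^*}\chi$. The operator $\cL^*$ is the sum of a smooth transport term and an operator bounded on every $H^k$. Thus $\chi_s$ is bounded in $C^2$ for $0\le s\le t$. Testing the equation for $d-d^0$ with $\chi_s$, we get
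\[
\langle d(t)-d^0(t),\chi\rangle=\int_0^t\big(\langle d,\nu\Delta\chi_s+U_{w_1}\cdot\nabla\chi_s\rangle-\langle U_d\cdot\nabla w_2,\chi_s\rangle\big)\,ds .
\]
The right side is at most $C_{T,\chi}\,rN$ in absolute value. So the functions $(d(t)-d^0(t))/N$ are bounded in $X$, and each of their Fourier coefficients tends to zero as $r\to0$, uniformly over all $r$-close pairs and $t\le T$. A bounded sequence in $X$ whose Fourier coefficients tend to zero is weakly null, and compact operators map it to a null sequence. Therefore
\[
\sup_{t\le T}\big(|\Pi(d-d^0)|+|B(d-d^0)|\big)\le\varepsilon(r)N,\qquad \varepsilon(r)\to0\ \text{ as } r\to0 .
\]
This gives \eqref{weak}. Inserting it in \eqref{Lp}, where the term containing $w_2$ is at most $C_TrN$, we obtain \eqref{strong}.
\end{proof}

\begin{lemma}\label{lem-sep}
There exist $r,\gamma,C,n_0>0$ with the following property. Suppose that $d(0)=0$, that the forces differ by $af$ on $[0,1]$, and that they agree for $t>1$. If the pair is $r$-close on $[0,n]$ with $n\ge n_0$, then $|a|\le Ce^{-\gamma n}$.
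\end{lemma}

\begin{proof}
On the range of $\Pi$, all eigenvalues of $\cL$ have positive real part. So $\int_0^1e^{s\cL}ds$ is invertible there, and by \eqref{seed}
\[
c_0=\frac12\Big|\int_0^1e^{s\cL}\Pi f\,ds\Big|>0 .
\]
By Lemma \ref{lem-comp} with $T=1$ and $\eta=c_0$, for small $r$ we have
\begin{equation}\label{start}
|\Pi d(1)|\ge c_0|a|,\qquad |d(1)|\le C|a| .
\end{equation}
By Lemma \ref{lem-dich}, there is $C_1$ such that for all $T\ge0$ and $g\in X$,
\[
\int_0^T|Be^{s\cL}g|\,ds\le C_1|e^{T\cL}\Pi g|+Ce^{\gamma_-T}|g| .
\]
Fix $M\ge4C_1$, independent of $r$, so large that $|d(1)|\le M|\Pi d(1)|$. We claim that there is an integer $T$ such that, for small $r$ and integers $1\le t\le n-T$, the inequality $|d(t)|\le M|\Pi d(t)|$ implies
\begin{equation}\label{cone}
|d(t+T)|\le M|\Pi d(t+T)|,\qquad |\Pi d(t+T)|\ge2|\Pi d(t)| .
\end{equation}
Indeed, let $Y=|e^{T\cL}\Pi d(t)|$. Then $|\Pi d(t)|\le Ce^{-\gamma_+T}Y$, and so $|d(t)|\le CMe^{-\gamma_+T}Y$. Apply Lemma \ref{lem-comp} on $[t,t+T]$, with $a=0$ and $\eta=1$. It gives
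\[
|\Pi d(t+T)|\ge\big(1-CMe^{-\gamma_+T}\big)Y,\qquad
|d(t+T)|\le\big(C_1+CMe^{-(\gamma_+-\gamma_-)T}\big)Y ,
\]
with $C$ independent of $T$. Choose $T$ so large that the first bound is at least $Y/2$, the second is at most $2C_1Y$, and $Y\ge4|\Pi d(t)|$. Then choose $r$. This proves \eqref{cone}.

By \eqref{start} and \eqref{cone}, $|\Pi d(1+jT)|\ge2^jc_0|a|$ whenever $1+jT\le n$. On the other hand, let $j\ge1$. Since $d=w_1-w_2$ and the pair is $r$-close, there is $s\in[jT,1+jT]$ with $|d(s)|\le C$. By \eqref{gron} with $a=0$, we get $|d(1+jT)|\le C$. Hence $|a|\le C2^{-j}$, and we take the largest admissible $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-esc}]
With $m$ as in \eqref{seed}, put $\xi=\beta_m(1)$ and write
\[
W(t)=W'(t)+\xi\min\{t,1\}f .
\]
The standard Gaussian variable $\xi$ is independent of the process $W'$. Fix a path of $W'$, and suppose that the event in the proposition occurs for two values $\xi_1,\xi_2$. The two solutions satisfy the assumptions of Lemma \ref{lem-sep} with $a=\sigma(\xi_1-\xi_2)$. So the set of such values of $\xi$ has diameter at most $C\sigma^{-1}e^{-\gamma n}$. The density of $\xi$ is bounded, and Fubini's theorem finishes the proof.
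\end{proof}

\section{Selective decay for the Navier-Stokes equation}

Throughout this section $0<\sigma\le\nu$, $\nu$ is small, and \eqref{data} holds. The constants $c,C$ depend only on $\mathbb T$, $\{b_m\}$ and $\Lambda_0$. We denote
\[
E=\|U\|^2,\qquad A=\sqrt E,\qquad \hat\omega=\frac\omega A,\qquad p_j=\frac{\|P_jU\|^2}{E},\qquad \Sigma=\{\lambda_j\} .
\]
The numbers $p_j$ form a probability distribution on $\Sigma$, with mean and variance
\[
\Lambda=\sum_j\lambda_jp_j=\frac{\|\omega\|^2}{E},\qquad
V=\sum_j(\lambda_j-\Lambda)^2p_j=\frac{\|\nabla\omega\|^2}{E}-\Lambda^2 .
\]

\subsection{Dissipation laws}

Define the non-increasing function
\[
\Lambda^\sharp(t)=\Lambda(0)-2\nu\int_0^tV\,ds .
\]

\begin{lemma}\label{lem-law}
There is an event $\mathcal G$ of probability at least $1-\sigma/2$ on which, for $0\le t\le t_*$,
\begin{equation}\label{law}
|\Lambda-\Lambda^\sharp|\le\sigma^{1/4},\qquad \Big|\log E+2\nu\int_0^t\Lambda\,ds\Big|\le\sigma^{1/4},
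\end{equation}
and $\sigma\|P_jW(t)\|\le\sigma^{1/4}$ for all $\lambda_j\le\Lambda_0$. Moreover, on $\mathcal G$,
\begin{equation}\label{range}
\Lambda\le2\Lambda_0,\qquad \nu^{1/4}\le\tfrac12e^{-4\Lambda_0\nu t}\le E\le2e^{-2\lambda_1\nu t},\qquad \nu\int_0^{t_*}V\,dt\le\Lambda_0 .
\end{equation}
\end{lemma}

\begin{proof}
The nonlinear term is orthogonal to $\psi$ and $\omega$. So
\begin{align*}
dE&=\big(-2\nu\|\omega\|^2+O(\sigma^2)\big)dt+2\sigma\langle\psi,dW\rangle,\\
d\|\omega\|^2&=\big(-2\nu\|\nabla\omega\|^2+O(\sigma^2)\big)dt+2\sigma\langle\omega,dW\rangle .
\end{align*}
Let $\tau$ be the first time at which $E=\nu^{1/4}$, $\Lambda=2\Lambda_0$ or $t=t_*$. Up to $\tau$, It\^o's formula gives
\begin{align*}
d\log E&=\big(-2\nu\Lambda+O(\sigma^2/E)\big)dt+dM_1,\\
d\Lambda&=\big(-2\nu V+O(\sigma^2/E)\big)dt+dM_2,
\end{align*}
where $M_1,M_2$ are martingales with $d\langle M_i\rangle\le C\sigma^2E^{-1}dt$. Since $\sigma\le\nu$, we have $\sigma^2\nu^{-1/4}t_*\le C\sigma^{3/4}\ell$. This bounds the integrated error terms, and also the quadratic variations of the $M_i$ and of the components of $\sigma P_jW$. By the exponential martingale inequality, \eqref{law} and the bound on $P_jW$ hold up to $\tau$, outside an event of probability at most $C\exp(-c\sigma^{-1/4}/\ell)\le\sigma/2$.

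Up to $\tau$ it follows that $\Lambda\le\Lambda_0+\sigma^{1/4}<2\Lambda_0$, and that
\[
E\ge\tfrac12e^{-4\Lambda_0\nu t}\ge\tfrac12\nu^{1/5}>\nu^{1/4}.
\]
Hence $\tau=t_*$. The other bounds in \eqref{range} follow from \eqref{law} and $\Lambda\ge\lambda_1$.
\end{proof}

\begin{lemma}\label{lem-var}
For every $j$,
\begin{equation}\label{var1}
V\ge(\Lambda-\lambda_j)(\lambda_{j+1}-\Lambda).
\end{equation}
If $\Lambda\le2\Lambda_0$, then $V\ge c\dist(\Lambda,\Sigma)$. If $\lambda_j\le\Lambda_0$ and $|\Lambda-\lambda_j|\le c$, then
\begin{equation}\label{var2}
\|(I-P_j)\hat\omega\|_{H^1}^2\le CV .
\end{equation}
\end{lemma}

\begin{proof}
No eigenvalue lies strictly between $\lambda_j$ and $\lambda_{j+1}$, so
\[
0\le\sum_i(\lambda_i-\lambda_j)(\lambda_i-\lambda_{j+1})p_i=V+(\Lambda-\lambda_j)(\Lambda-\lambda_{j+1}).
\]
This gives the first two claims. The left side of \eqref{var2} equals $\sum_{i\ne j}\lambda_i^2p_i$, and $\lambda_i\le C|\lambda_i-\Lambda|$ for $i\ne j$.
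\end{proof}

\subsection{The case of a general torus}

Fix $\delta>0$, and assume for now that $\ell\le\nu^{-1/2}$. We write $o(1)$ for quantities which tend to zero with $\nu$, for fixed $\delta$, uniformly in all other parameters.

Let $\mathcal U$ be the set of eigenfunctions $\phi$ with eigenvalue at most $\Lambda_0$, $\|U_\phi\|=1$ and $\dist_{H^1}(\phi,\cS)\ge\delta/2$. This set is compact, and all its elements are unstable. So it is covered by finitely many $H^1$ balls with centers $\phi_i\in\mathcal U$ and radii $r_i/2$, where $r_i,\gamma_i$ are the constants of Proposition \ref{prop-esc} for $\phi_i$. Fix $K\ge1$ with $K\gamma_i\ge6$ for all $i$.

For an integer $0\le n\le t_*$, define the \emph{window}
\[
I_n=\big[n,\ n+\lceil K\ell/A(n)\rceil\big].
\]
On $\mathcal G$ we have $\nu^{1/8}\le A(n)\le2$, and hence
\begin{equation}\label{win}
K\ell\le A(n)|I_n|\le2K\ell,\qquad |I_n|\le\nu^{-3/4}.
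\end{equation}
We call the window \emph{quiet} if $I_n\subset[0,t_*]$ and $\int_{I_n}V\,dt\le\ell^{-4}|I_n|$. The next lemma says that quiet windows occur only near $\cS$.

\begin{lemma}\label{lem-quiet}
There is an event $\mathcal G'\subset\mathcal G$ of probability at least $1-\sigma$ on which every quiet window $I_n$ satisfies
\[
\dist_{H^1}(\hat\omega(t),\cS)\le\tfrac34\delta+C\sqrt{V(t)}\qquad\text{for a.e. } t\in I_n .
\]
\end{lemma}

\begin{proof}
\emph{Step 1. The exceptional events.} Put
\[
\tilde\omega_n(s)=A(n)^{-1}\omega\big(n+s/A(n)\big).
\]
Conditionally on the past up to time $n$, this is a solution of \eqref{NS} with viscosity $\nu/A(n)$, noise size $\sigma A(n)^{-3/2}$, and a Wiener process with the law of $W$. Let $\mathcal E_{n,i}$ be the event that $\nu^{1/8}\le A(n)\le2$ and
\begin{equation}\label{bad}
\int_h^{h+1}\|\tilde\omega_n(s)-\phi_i\|_{H^1}\,ds\le r_i\qquad\text{for } h=0,\dots,\lfloor K\ell\rfloor-1 .
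\end{equation}
For such $A(n)$ the new viscosity is at most $\nu^{7/8}\le r_i$, and the new noise size is at least $\sigma/3$. By Proposition \ref{prop-esc} and the choice of $K$, we get $\mathbb P(\mathcal E_{n,i})\le\sigma^4$ for small $\nu$. There are at most $\sigma^{-2}$ pairs $(n,i)$. We obtain $\mathcal G'$ by removing all the $\mathcal E_{n,i}$ from $\mathcal G$.

\emph{Step 2. A quiet window stays near one eigenfunction.} Work on $\mathcal G'$, and let $I=I_n$ be quiet. By \eqref{law} and \eqref{win}, we have $A(t)/A(n)=1+o(1)$ and $\Lambda(t)=\Lambda(n)+o(1)$ on $I$. There is $t'\in I$ with $V(t')\le\ell^{-4}$. By Lemma \ref{lem-var}, $\Lambda=\lambda_j+o(1)$ on $I$ for some $\lambda_j\le\Lambda_0$, and so \eqref{var2} holds on $I$. In particular $\hat\omega(t')=\phi_*+o(1)$ in $H^1$, where $\phi_*$ is in the range of $P_j$ and $\|U_{\phi_*}\|=1$.

Next we bound the motion inside the eigenspace. Write $\omega=\varphi+w$ with $\varphi=P_j\omega$. As $U_\varphi\cdot\nabla\varphi=0$, we have $U\cdot\nabla\omega=\nabla\cdot(U_w\varphi+Uw)$. Therefore
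\[
\|P_j(U\cdot\nabla\omega)\|\le C\|\omega\|\|w\|\le CA^2\sqrt V .
\]
By the Cauchy-Schwarz inequality and \eqref{win},
\begin{equation}\label{sqrtV}
A(n)\int_I\sqrt V\,dt\le A(n)|I|\,\ell^{-2}\le2K/\ell=o(1).
\end{equation}
Projecting \eqref{NS} by $P_j$, we get for $t\in I$
\[
\frac{\|P_j\omega(t)-P_j\omega(t')\|}{A(n)}\le CA(n)\int_I\sqrt V\,ds+C\nu|I|+2\sigma^{1/4}\nu^{-1/8}=o(1).
\]
Together with \eqref{var2}, this shows that on $I$
\begin{equation}\label{close}
\|\hat\omega(t)-\phi_*\|_{H^1}+\|A(n)^{-1}\omega(t)-\phi_*\|_{H^1}\le o(1)+C\sqrt{V(t)} .
\end{equation}

\emph{Step 3. This eigenfunction is near $\cS$.} Suppose that $\phi_*\in\mathcal U$. Then $\|\phi_*-\phi_i\|_{H^1}\le r_i/2$ for some $i$. By \eqref{close} and \eqref{sqrtV}, each integral in \eqref{bad} is at most $r_i/2+o(1)\le r_i$. Thus $\mathcal E_{n,i}$ occurs, which is impossible on $\mathcal G'$. So $\dist_{H^1}(\phi_*,\cS)<\delta/2$, and the lemma follows from \eqref{close}.
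\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} i)]
The energy bound is contained in \eqref{range}. If $\ell>\nu^{-1/2}$, then $t_*\le C\nu^{-1}\log\ell$ and \eqref{main3} is trivial; in this case we put $\mathcal G'=\mathcal G$. Otherwise we work on the event $\mathcal G'$ of Lemma \ref{lem-quiet}. Split $[0,t_*]$ into the sets
\[
J_0=\{t:\dist(\Lambda^\sharp(t),\Sigma)\ge\ell^{-4}\},\qquad J_j=\{t:|\Lambda^\sharp(t)-\lambda_j|<\ell^{-4}\}.
\]
For small $\nu$, only the $J_j$ with $\lambda_j\le\Lambda_0$ can be nonempty.

Since $\sigma^{1/4}=e^{-\ell/4}$ is much smaller than $\ell^{-4}$, \eqref{law} and Lemma \ref{lem-var} give
\[
-\frac{d\Lambda^\sharp}{dt}\ge c\nu\dist(\Lambda^\sharp,\Sigma)\qquad\text{on } J_0 .
\]
The function $\Lambda^\sharp$ is absolutely continuous and non-increasing, with values in $[0,\Lambda_0]$. Therefore
\[
|J_0|\le\frac C\nu\int_0^{\Lambda_0}\frac{dx}{\dist(x,\Sigma)+\ell^{-4}}\le\frac{C\log\ell}{\nu}.
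\]

Each $J_j$ with $j\ge1$ is an interval, and $\nu\int_{J_j}V\,dt\le\ell^{-4}$. Cover $[0,t_*]$ by consecutive windows, the first starting at $0$ and each of the others at the end of the previous one. At most two of them meet $J_j$ without being contained in it, and by \eqref{win} their total length is at most $1/\nu$. The windows contained in $J_j$ which are not quiet have total length at most
\[
\ell^4\int_{J_j}V\,dt\le1/\nu .
\]

It remains to consider the quiet windows. In these, by Lemma \ref{lem-quiet}, the inequality $\dist_{H^1}(\hat\omega,\cS)>\delta$ forces $V\ge c\delta^2$. By \eqref{range}, such times have measure at most $C\delta^{-2}/\nu$.

In total, the set in \eqref{main3} has measure at most $C\nu^{-1}(\log\ell+\delta^{-2})$. Finally $\delta^{-2}\le\log\ell$ when $\nu$ is small.
\end{proof}

\subsection{The case of a generic torus}

\begin{proof}[Proof of Theorem \ref{thm1}]
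Let $g=\lambda_2-\lambda_1$. By Theorem \ref{thm2} ii), $\|\phi\|^2=\lambda_1$ for all $\phi\in\cS$. Since $\Lambda=\|\hat\omega\|^2$, we can fix $\delta$ so that $\dist_{H^1}(\hat\omega,\cS)\le\delta$ implies $\Lambda\le\lambda_1+g/4$. We work on $\mathcal G'$. By \eqref{main3}, there is a time
\[
t_1\le\min\{t_*,\ C\nu^{-1}\log\ell\}
\]
such that either $t_1=t_*$ or $\Lambda(t_1)\le\lambda_1+g/4$.

In the second case put $x=\Lambda^\sharp-\lambda_1$, so that $x\le g/2$ on $[t_1,t_*]$. By \eqref{var1} and \eqref{law}, we have $V\ge x(g-x)-C\sigma^{1/4}$. As long as $x\ge\sigma^{1/8}$, it follows that
\[
\frac d{dt}\log\frac x{g-x}=-\frac{2\nu gV}{x(g-x)}\le-2\nu g\big(1-C\sigma^{1/8}\big).
\]
Now $\sigma^{1/8}\nu t_*=o(1)$, and $x$ is non-increasing. Also $\sigma^{1/8}\le\nu^{1/10}\le e^{-2g\nu t_*}$. Hence
\[
\Lambda(t)-\lambda_1\le2ge^{-2g\nu(t-t_1)}+2\sigma^{1/8}\le Ce^{-2g\nu(t-t_1)}\qquad\text{on } [t_1,t_*].
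\]
On $[0,t_1]$ we use $\Lambda\le2\Lambda_0$. In both cases we obtain
\[
\Lambda(t)-\lambda_1\le\ell^Ce^{-2g\nu t}\quad\text{on } [0,t_*],\qquad \nu\int_0^{t_*}(\Lambda-\lambda_1)\,dt\le C\log\ell .
\]
The second bound, together with \eqref{law} and \eqref{range}, gives \eqref{main1}. The first gives \eqref{main2}, because
\[
\|(I-P_1)\omega\|^2=E\sum_{j\ge2}\lambda_jp_j\le\frac{\lambda_2}{g}(\Lambda-\lambda_1)E .\qedhere
\]
\end{proof}

\begin{remark}\label{rem-small}
On a generic torus it is enough that $b_m\ne0$ for all large $m$. The noise coefficients were needed only in \eqref{seed}. Suppose that $\Pi e_m=0$ for all large $m$. Then the range of $\Pi^*$ consists of trigonometric polynomials, and one of them is an eigenfunction of $\cL_\phi^*$ with nonzero eigenvalue. Take a nonzero component of it on a chain $q+\mathbb Zk$. The vector $q$ is not parallel to $k$, since $\cL_\phi^*$ vanishes on such chains. In the notation of \eqref{chain}, the adjoint acts on the chain as $i\kappa L\sin y$. If $f_n$ is the last mode present, the image contains $f_{n+1}$, because $\rho_{n+1}\ne0$. This is a contradiction.
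\end{remark}

\begin{remark}\label{rem-time}
The time of selection cannot be $o(1/\nu)$ for all data. On a generic torus, let $\omega(0)$ be the multiple of
\[
\cos(k_1\cdot z)-\epsilon\cos(3k_1\cdot z)
\]
with unit energy. For small $\epsilon>0$, its $L^4$ norm is strictly less than that of the lowest bar states with unit energy. By It\^o's formula, $\|\omega\|_{L^4}$ increases by at most $o(1)$, in probability, up to time $1/\nu$. Also $E\ge1-C\tau-o(1)$ up to time $\tau/\nu$. So for small $\tau$, with probability tending to one, $\hat\omega$ stays at a fixed positive $L^2$ distance from these bar states on $[0,\tau/\nu]$.
\end{remark}

\subsection{Further issues and dipole states}

In the proof of Theorem \ref{thm1}, the assumptions on the torus were used only to know that $\cS$ lies in the range of $P_1$. So \eqref{main1} and \eqref{main2} hold on any torus for which all eigenfunctions with eigenvalue in $(\lambda_1,\Lambda_0]$ are unstable. On the square torus, the range of $P_1$ is the family of bars and dipoles. By Theorem \ref{thm2}, their selection from arbitrary data is thus reduced to a linear question about the higher eigenfunctions. These are now superpositions of several waves, and their streamlines have saddle points. We do not know whether all of them are unstable; see \cite{CCDV} for the Taylor-Green vortex.

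The factor $\log\ell$ comes from one scenario, in which the solution returns almost exactly to an unstable bar state after each departure. An estimate showing that each departure causes an irreversible loss by mixing should remove it.

\section{Appendix}

The following is a Floquet version of the lemma on neutral modes in \cite[Appendix]{LX}.

\begin{lemma}\label{lem-app}
Let $\kappa\ne0$, $\theta$ and $c\ne0$ be real. Suppose that $\psi\in H^2_{loc}(\mathbb R)$ satisfies $\psi(y+2\pi)=e^{2\pi i\theta}\psi(y)$ and
\begin{equation}\label{ray}
(\sin y-c)(\kappa^2\psi-\psi'')=\sin y\ \psi .
\end{equation}
Then $\psi=0$.
\end{lemma}

\begin{proof}
Let $u=\sin y-c$ and $F=\psi/u$. Where $u\ne0$, equation \eqref{ray} reads $(u^2F')'=\kappa^2u^2F$. So on any compact interval $[a,b]$ on which $u\ne0$,
\begin{equation}\label{id}
\int_a^bu^2\big(|F'|^2+\kappa^2|F|^2\big)dy=\Big[\psi'\bar\psi-\frac{u'}u|\psi|^2\Big]_a^b .
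\end{equation}
If $|c|>1$, we integrate over a period. The right side vanishes, and so $\psi=0$.

Let $0<|c|\le1$, and let $y_0$ be a zero of $u$. Then $\sin y_0\ne0$, so \eqref{ray} shows that $\psi/u$ is square integrable near $y_0$. Since $\psi\in C^1$, this forces $\psi(y_0)=0$ and $|\psi|\le C|y-y_0|$. Also $|u'/u|\le C/|y-y_0|$ near $y_0$. Thus the expression in brackets in \eqref{id} tends to zero at $y_0$. Letting $a$ and $b$ tend to two consecutive zeros of $u$, we find that $\psi=0$ between them. Hence $\psi=0$ everywhere.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} M. Beck and C. E. Wayne, Metastability and rapid convergence to quasi-stationary bar states for the two-dimensional Navier-Stokes equations, Proc. Roy. Soc. Edinburgh Sect. A 143 (2013), 905--927.

\bibitem{BS} F. Bouchet and E. Simonnet, Random changes of flow topology in two-dimensional and geophysical turbulence, Phys. Rev. Lett. 102 (2009), 094504.

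\bibitem{CCDV} G. Cao-Labora, M. Colombo, M. Dolce and P. Ventura, Instability of two-dimensional Taylor-Green vortices, arXiv:2601.23040.

\bibitem{CJWZ} Q. Chen, H. Jia, D. Wei and Z. Zhang, Asymptotic stability of the Kolmogorov flow at high Reynolds numbers, arXiv:2510.13181.

\bibitem{DJ} J. Dahne and H. Jia, Dynamics of the linearized two-dimensional Euler equation around the symmetric dipole, arXiv:2611.35351.

\bibitem{DMW} H. R. Dullin, R. Marangell and J. Worthington, Instability of equilibria for the two-dimensional Euler equations on the torus, SIAM J. Appl. Math. 76 (2016), 1446--1470.

\bibitem{FS} C. Foias and J.-C. Saut, Asymptotic behavior, as $t\to+\infty$, of solutions of Navier-Stokes equations and nonlinear spectral manifolds, Indiana Univ. Math. J. 33 (1984), 459--477.

\bibitem{IMM} S. Ibrahim, Y. Maekawa and N. Masmoudi, On pseudospectral bound for non-selfadjoint operators and its application to stability of Kolmogorov flows, Ann. PDE 5 (2019).

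\bibitem{KL} G. Keller and C. Liverani, Stability of the spectrum for transfer operators, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 28 (1999), 141--152.

\bibitem{Ki} Y. Kifer, The exit problem for small random perturbations of dynamical systems with a hyperbolic fixed point, Israel J. Math. 40 (1981), 74--96.

\bibitem{Kr} R. H. Kraichnan, Inertial ranges in two-dimensional turbulence, Phys. Fluids 10 (1967), 1417--1423.

\bibitem{KS} S. Kuksin and A. Shirikyan, Mathematics of Two-Dimensional Turbulence, Cambridge University Press, 2012.

\bibitem{Li} Y. C. Li, Invariant manifolds and their zero-viscosity limits for Navier-Stokes equations, arXiv:math/0505390.

\bibitem{LX} Z. Lin and M. Xu, Metastability of Kolmogorov flows and inviscid damping of shear flows, Arch. Ration. Mech. Anal. 231 (2019), 1811--1852; arXiv:1707.00278.

\bibitem{MW} A. Majda and X. Wang, Nonlinear Dynamics and Statistical Theories for Basic Geophysical Flows, Cambridge University Press, 2006.

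\bibitem{MM} W. H. Matthaeus and D. Montgomery, Selective decay hypothesis at high mechanical and magnetic Reynolds numbers, Ann. New York Acad. Sci. 357 (1980), 203--222.

\bibitem{MS} L. D. Meshalkin and Ya. G. Sinai, Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid, J. Appl. Math. Mech. 25 (1961), 1700--1705.

\bibitem{Po} L. S. Pontryagin, Hermitian operators in spaces with indefinite metric, Izv. Akad. Nauk SSSR Ser. Mat. 8 (1944), 243--280.

\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, Linear inviscid damping and enhanced dissipation for the Kolmogorov flow, Adv. Math. 362 (2020), 106963.

\bibitem{YMC} Z. Yin, D. C. Montgomery and H. J. H. Clercx, Alternative statistical-mechanical descriptions of decaying two-dimensional turbulence in terms of ``patches'' and ``points'', Phys. Fluids 15 (2003), 1937--1953.

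\end{thebibliography}

\end{document}
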